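\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\sC}{{}^*{\mathbb C}}
\newcommand{\vr}{\varrho}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\quad}
\newcommand{\pf}[1]{\medskip\noindent{\sl #1}\quad}
\newcommand{\bib}[1]{\smallskip\noindent[#1]\quad}
\begin{document}
\title{Symplectic monodromy of fibrations and the singularities of their limit fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f:X\to B$ be a smooth projective morphism with connected fibres over a quasi-projective
base. If the family extends smoothly across a point at infinity of $B$, then its monodromy around
that point is trivial, in whatever sense one measures it. We are concerned with the opposite
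implication: does trivial monodromy prevent the fibres from degenerating? The model is the theorem
of Griffiths [G, Thm.~9.5] that a period map extends across a puncture with finite monodromy. For
abelian varieties this is the criterion of N\'eron, Ogg and Shafarevich. For Calabi--Yau manifolds
it leads to a limit with canonical singularities [W], [Ta], [To].

For manifolds of general type, cohomology is too coarse. In the case of curves one repairs this by
passing to nonabelian cohomology: the stable limit is smooth exactly when the outer action on the
fundamental group has finite order (see [O]). Jost and Zuo [JZ] carried another theorem of [G],
the one on $(p,q)$ components, over to representations of fundamental groups in all dimensions.
For our question, however, such representations no longer suffice in dimension two. Take the
Campedelli surfaces that are $({\mathbb Z}/2)^3$-covers of $\PP^2$ branched along seven lines, and
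let two of the lines come together. The stable limit is not normal [AP]. Yet the fibres have
$p_g=q=0$ and finite fundamental group, so the monodromy has finite order on both abelian and
nonabelian cohomology. Products give examples in all higher dimensions.

There is a finer monodromy, which acts on the fibre itself. A polarization makes the fibres
symplectic, and parallel transport around a loop is a symplectomorphism, well defined up to
Hamiltonian isotopy. We show that it gives a criterion of N\'eron--Ogg--Shafarevich type in every
dimension. If the fibres have good minimal models and the symplectic monodromy is trivial, then
the family has a minimal model whose central fibre is reduced, irreducible, normal and Kawamata log
terminal (klt); see Thm.~1. In particular, a degeneration of manifolds of general type whose stable
limit is reducible, non-normal or otherwise not klt has symplectic monodromy of infinite order.
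No Torelli theorem is assumed, the geometric genus may vanish, and there is no monotonicity or
semipositivity condition on the fibres.

This has a consequence for the fundamental group of the base. Lu, Sun and Zuo [LSZ], [Z] expect
the base of a family with maximal variation to have a large fundamental group. They obtain this
from Torelli theorems where these hold, and in a weak form for certain elliptic surfaces. For
fibres of general type, we find that every loop around a non-klt limit has infinite order in
$\pi_1(B)$.

Both results come from a statement about a single pluricanonical form (Thm.~2). Trivial monodromy
produces holomorphic sections of bounded area over arbitrarily long annuli, through any general
point. In the limit these become one section over a non-archimedean annulus. The limit may depend
on the chosen point in an uncontrolled way, but derivations of the ground field still provide
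Jacobi fields along it. The maximum principle for their determinant then gives the theorem.

\head{Remark} Infinite order of monodromy has been established by Floer theory or gauge theory
for Dehn twists and for classes of isolated singularities; see [S2], [Mc], [KLMM]. I know of no
earlier result for arbitrary non-klt degenerations of general type. The way we produce sections
goes back to Seidel [S1] and Lalonde, McDuff and Polterovich [LMP]. Pieloch [P] applied Floer
theory to sections of algebraic families with singular fibres. Our use of the maximum principle is
modelled on the skeletal curves of Keel and Yu [KY] and on Temkin's norm on pluricanonical forms
[Te]. The passage from pluricanonical forms to minimal models follows Nicaise and Xu [NX].

\section{Results and proofs}

Let $C$ be a smooth affine complex curve, which we may shrink around a point $0$. Let $t$ be a
regular function with a simple zero at $0$ and no other zero, and put $C^*=C\setminus\{0\}$. A
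{\it degeneration} is a smooth projective morphism $X^*\to C^*$ with connected fibres of dimension
$n\ge1$, together with a relatively ample line bundle $L$.

\head{Theorem 1} {\sl Let $X^*\to C^*$ be a degeneration whose very general fibre has a good
minimal model; for instance, the fibres are of general type or have semi-ample canonical bundle.

{\bf a)} If the symplectic monodromy around $0$ is trivial, then $X^*$ is birational over $C$ to a
normal variety $X'$, projective over $C$, such that $K_{X'}$ is semi-ample over $C$ and the
scheme-theoretic fibre over $0$ is reduced, irreducible, normal and klt.

{\bf b)} If the monodromy has finite order $e$, the same holds after a base change with
ramification index $e$ at $0$.

{\bf c)} If the fibres are of general type and the monodromy has finite order, then the stable
limit of their canonical models is irreducible, normal and klt.}

\medskip
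Stable limits are meant in the sense of Koll\'ar, Shepherd-Barron and Alexeev [Ko]. The monodromy
is defined as follows. For a smooth polarized family over a base $B$, represent $c_1(L)$ by a
closed form $\Omega$ that is K\"ahler on the fibres. The $\Omega$-orthogonal complements of the
fibres form a connection. Its holonomy is symplectic, and it is Hamiltonian along contractible
loops. For a fibre $(M,\omega)$ we thus obtain the {\it symplectic monodromy}
$$\pi_1(B)\longrightarrow {\rm Symp}(M,\omega)/{\rm Ham}(M,\omega).$$
A loop has trivial monodromy if and only if the bundle over it extends over a disc, together with
a closed $2$-form that is nondegenerate on the fibres [MS, Ch.~6]. This condition does not depend
on the choice of $\Omega$. Indeed, two choices $\Omega$ and $\Omega+d\eta$ are joined on a collar
by $\Omega+d(\chi\eta)$, where $\chi$ is a cut-off function on the base. It is also unchanged when
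$L$ is replaced by a power.

\head{Corollary} {\sl Let $X\to B$ be a smooth polarized family of manifolds of general type over
a smooth quasi-projective variety. Let $C^*\to B$ be a morphism for which the stable limit at $0$
is not klt, and let $\gamma$ be the image of a small loop around $0$. Then $\gamma$ has infinite
order in $\pi_1(B)$, and its monodromy has infinite order in ${\rm Symp}/{\rm Ham}$. If
$b_1(M)=0$ or $L=K_{X/B}$, the monodromy also has infinite order in $\pi_0{\rm Symp}(M,\omega)$.

In particular, if $\pi_1(B)$ or the monodromy group is a torsion group, then the closure of the
image of $B$ in the moduli space of stable varieties consists of klt varieties.}

\head{Remark 1} One cannot replace ``klt'' by ``smooth'' in c). A smooth family of minimal
surfaces of general type has trivial local monodromy, while its special fibre may contain
$(-2)$-curves. I do not know whether ``klt'' can be replaced by ``canonical'', and no converse is
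claimed. The Corollary says nothing about families all of whose limits are klt, so it does not
settle the conjecture of [LSZ].

\medskip
We shall use two known theorems.

\head{Theorem} (Hacon--Xu [HX, Thm.~2.12 and Cor.~2.9], with finite generation from [BCHM])
{\sl Let $(X,\Delta)$ be a $\Q$-factorial klt pair, projective and surjective over $C$, whose very
general fibre has a good minimal model. Then any $(K_X+\Delta)$-minimal model program over $C$
with scaling of an ample divisor terminates with a good minimal model.}

\head{Theorem} (Fukaya--Ono [FO], Li--Tian [LT]) {\sl Every closed symplectic manifold has genus
zero Gromov--Witten invariants, which are unchanged under deformation of the symplectic form. They
agree with the signed count of curves when the moduli space is regular. If the invariant of a
class with one point constraint is nonzero, then for every compatible almost complex structure a
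stable map in this class passes through every point.}

\medskip
Take the closure of $X^*$ in a relative projective embedding by a power of $L$, and resolve by
blowing up in the central fibre. We obtain a smooth model $X\subset\PP^N\times C$ of $X^*$ on
which $\cO(1)$ extends a power of $L$. We may assume that its central fibre $Y=\sum N_iY_i$ has
simple normal crossing support $D=\sum Y_i$. The sheaf
$$\Omega^1_{X/C}(\log)=\Omega^1_X(\log D)\big/\cO_X\tfrac{dt}{t}$$
is locally free of rank $n$, with determinant $\cO_X(K_X+D)$. The next theorem requires no
assumption on minimal models.

\head{Theorem 2} {\sl Suppose that the symplectic monodromy around $0$ is trivial. Let $m\ge1$,
and let $s$ be a section of $\cO_X(m(K_X+D))$ that does not vanish identically on $D$. Then:

{\bf a)} $s$ vanishes identically on $Y_i\cap Y_j$ for all $i\ne j$;

{\bf b)} there is a component $Y_i$ with $N_i=1$ on which $s$ does not vanish identically.}

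\medskip
In the language of [MN], part a) says that the Kontsevich--Soibelman skeleton of $s$ is a finite
set.

\pf{Proof of Theorem 1} For small rational $\epsilon>0$ the pair $(X,D-\epsilon Y)$ is klt, and
$Y$ is a principal divisor. By the theorem of Hacon and Xu, a $(K_X+D)$-minimal model program over
$C$ therefore ends with a $\Q$-factorial dlt pair $(X',D')$ such that $K_{X'}+D'$ is semi-ample
over $C$. Here $D'$ is the reduced central fibre. We use the following standard properties of such
a program. For divisible $m$, the sections of $m(K_X+D)$ and of $m(K_{X'}+D')$ are the same. On
$X$ they vanish along every contracted divisor. Finally, $X\dashrightarrow X'$ is an isomorphism
over the generic point of each log canonical centre of $(X',D')$ [BCHM, Lemma 3.10.11].

The divisor $D'$ is connected. If it were reducible, two of its components would meet along a log
canonical centre of codimension two. By semi-ampleness, some section $s$ would be nonzero at the
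generic point of this centre. On $X$, this contradicts Theorem 2a). So $D'$ is irreducible,
$(X',D')$ is plt and $D'$ is normal [KM, 5.51].

Now choose $s$ nonzero at the generic point of $D'$. All components of $D$ other than the strict
transform of $D'$ are contracted, so $s$ vanishes along them. By Theorem 2b), $D'$ has multiplicity
one in the central fibre. Thus $D'$ is the principal divisor of $t$. It follows that $K_{X'}$ is
semi-ample over $C$, and $D'$ is klt by adjunction [KM, 5.50]. This proves a).

Part b) follows because the base change replaces the monodromy by its $e$-th power. For c), make
this base change and let $X'\to X^c$ be the birational morphism defined by $K_{X'}$. If $Y^c$ is
the central fibre of $X^c$, then $K_{X^c}+Y^c$ pulls back to $K_{X'}+D'$. Hence $(X^c,Y^c)$ is plt
and $K_{X^c}$ is ample over $C$. So $Y^c$ is the stable limit, and it is irreducible, normal and
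klt as before. \hfill$\square$

\pf{Proof of the Corollary} The first assertion is Theorem 1c) for the pulled back family. The
last one follows because every point of the closure is a limit along some curve.

Suppose that a power of the monodromy is symplectically isotopic to the identity. The isotopy
trivializes the symplectic bundle over the corresponding loop as $M\times S^1$. Its flux is, up to
sign, the component of $[\Omega]$ in $H^1(M)\otimes H^1(S^1)$. This vanishes if $b_1(M)=0$. It also
vanishes if $L=K_{X/B}$, since the vertical tangent bundle is then pulled back from $M$ and has
first Chern class $-[\Omega]$. An isotopy with zero flux ends at a Hamiltonian diffeomorphism
[MS, Ch.~10], which is a contradiction. \hfill$\square$

\pf{Proof of Theorem 2} After rescaling, $t$ identifies a neighbourhood of $0$ with the disc
$|t|<2$. Over this disc let $\Omega$ be the K\"ahler form on $X$ induced by the Fubini--Study form
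and $i\,dt\wedge d\bar t$. The fibres $X_t$ with small $t\ne0$ carry the nonzero pluricanonical
form $s$, so they are not uniruled. Hence the rational curves in such a fibre are contained in a
countable union of proper subvarieties.

The hypothesis on the monodromy is used only in the following claim.

\head{Claim 1} {\sl There is a constant $A$ with the following property. Let $0<\epsilon<1$, and
let $y\in X$ with $\epsilon<|t(y)|<1$ lie on no rational curve in its fibre. Then there is a
holomorphic section $u$ of $X$ over $\{\epsilon<|t|<1\}$ that passes through $y$ and satisfies
$\int u^*\Omega\le A$.}

\pf{Proof of Claim 1} Since the monodromy is trivial, the part of $X$ over $0<|t|\le1$ extends to a
smooth fibre bundle $E$ over $\PP^1\setminus\{0\}$, and $\Omega$ extends to a closed form on $E$
that is nondegenerate on the fibres. Let $\xi_1,\xi_2$ be the horizontal lifts of the coordinate
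fields of a local coordinate $x_1+ix_2$ on the base. Then
$$\rho=\max_{\rm fibre}|\Omega(\xi_1,\xi_2)|\;|dx_1\wedge dx_2|$$
is a continuous density on $\PP^1\setminus\{0\}$.

We check that $\rho$ is integrable. For $0<|t|\le1$ and $t=x_1+ix_2$, the function
$\Omega(\xi_1,\xi_2)$ is a constant multiple of $\|dt\|^{-2}$. Near a point of $Y$ we can write
$t=\prod z_i^{N_i}$ in analytic coordinates. With $\nu=\sum N_i$ this gives
$$\|dt\|\ \ge\ c\,|t|/\min_i|z_i|\ \ge\ c\,|t|^{1-1/\nu}.$$
Since $|t|^{-2+2/\nu}$ is integrable, $A=2\int\rho$ is finite.

Define a smooth map $g:S^2=\PP^1\to\PP^1\setminus\{0\}$ by $g(re^{i\theta})=h(r)e^{i\theta}$. Here
$h>0$ has a single critical point, $h(r)=r$ for $r\ge\epsilon$, and $h(r)=1/r$ near $0$. Every
point has at most two preimages under $g$, so $\int g^*\rho\le A$. Let $\pi:P=g^*E\to S^2$, and
denote the pull back of $\Omega$ by $\Omega_P$.

The target of $g$ is contractible, so $g$ is homotopic to a constant map. For large $\kappa$, the
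symplectic manifold $(P,\Omega_P+\kappa\pi^*\omega_{S^2})$ is therefore deformation equivalent to
the product $M\times S^2$. Let $\sigma\in H_2(P)$ correspond to $[{\rm pt}\times S^2]$. Then
$\Omega_P(\sigma)=0$. For a product almost complex structure, the stable maps in this class are
exactly the spheres ${\rm pt}\times S^2$, and they are regular. So the invariant of $\sigma$ with
one point constraint is $1$.

Choose a compatible complex structure on the vertical tangent bundle of $P$ that is the given one
over $\epsilon\le|t|\le1$. On the horizontal planes use the complex structure of $S^2$. The
resulting $J$ is compatible with $\Omega_P+\kappa\pi^*\omega_{S^2}$ for large $\kappa$, and $\pi$
is $J$-holomorphic. Over the annulus, $J$ is the complex structure of $X$, because $\Omega$ is
K\"ahler there.

Some $J$-holomorphic stable map in the class $\sigma$ passes through $y$. It consists of a section
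$u$ and of spheres in fibres. By the assumption on $y$, the section passes through $y$. The spheres
have nonnegative $\Omega_P$-area, so $\int_{S^2}u^*\Omega_P\le0$. Pointwise, $u^*\Omega_P$ is the
sum of a nonnegative vertical term and a horizontal term that is bounded in absolute value by
$g^*\rho$. Its integral over the complement of the annulus is thus at least $-A$. Hence its
integral over the annulus is at most $A$. \hfill$\square$

\pf{The limit field.} Put $\vr_j=e^{-j}$ and fix a nonprincipal ultrafilter on the indices $j$.
Statements about $j$ will be meant for almost all $j$ with respect to it. Let $\sC$ be the
ultrapower of $\C$. For $c=(c_j)\in\sC$ put
$$v(c)=\lim_j\frac{\log|c_j|}{\log\vr_j}\in[-\infty,\infty].$$
The elements with $v>-\infty$ form a valuation ring of $\sC$. Its maximal ideal consists of the
elements with $v=\infty$, which we call {\it negligible}. Its residue field $K$ is Robinson's
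field of asymptotic numbers [LR]. It is algebraically closed, and $v$ is a valuation on it with
value group $\R$. It contains $\C$ and the elements $\vr^\gamma=(\vr_j^\gamma)$ for $\gamma\in\R$.

Let $F\supset\C$ be a maximal subfield of the valuation ring of $K$. As the residue characteristic
is zero, $F$ maps isomorphically onto the residue field. So $K$ is an immediate extension of
$F(\vr^\gamma:\gamma\in\R)$. By Kaplansky's uniqueness theorem for maximal immediate extensions
[Ka], $K$ embeds over this subfield into the Hahn series field
$$H=F((\vr^{\R})),$$
which is complete and algebraically closed. A derivation $d$ of $F$ and an additive map
$\lambda:\R\to\Q$ with $\lambda(1)=0$ define a derivation of $H$ by
$$\partial_{d,\lambda}\Big(\sum a_\gamma\vr^\gamma\Big)
=\sum\big(d(a_\gamma)+\lambda(\gamma)a_\gamma\big)\vr^\gamma .$$
It satisfies
\begin{equation}\label{der}
v(\partial_{d,\lambda}c)\ge v(c),\qquad \partial_{d,\lambda}\vr=0 .
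\end{equation}

\pf{The point and the derivations.} We treat both parts of the theorem together.

For a), assume to the contrary that $s$ does not vanish identically on a component $Z$ of
$Y_1\cap Y_2$. Near the generic point of $Z$, choose an equation $z_1$ of $Y_1$ and regular
functions $w_1,\dots,w_{n-1}$ that restrict to \'etale coordinates on $Z$. Put
$\vartheta=dw_1\wedge\dots\wedge dw_{n-1}\wedge dz_1/z_1$.

For b), let $Z=Y_1$ be any component on which $s$ does not vanish identically. Choose
$w_1,\dots,w_n$ in the same way, and put $\vartheta=dw_1\wedge\dots\wedge dw_n$.

In both cases $s=\varphi\,\vartheta^{\otimes m}$, where $\varphi$ is a unit at the generic point
of $Z$. Let $k\subset\C$ be a finitely generated field over which all these data are defined,
including $C$, $0$, $t$, the embedding of $X$ and the $Y_i$. Choose $x\in Z(\C)$ generic over $k$.
The numbers $c_l=w_l(x)$ are algebraically independent over $k$.

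There are points $y_j\to x$ of $X$ with
$$t(y_j)=\vr_j,\qquad w_l(y_j)=c_l,\qquad\mbox{and, in case a),}\quad z_1(y_j)=\vr_j^\alpha ,$$
where $\alpha$ is a fixed irrational number in $(0,1/N_1)$. To see this, use analytic coordinates
at $x$ in which $t=z_1^{N_1}z_2^{N_2}$, respectively $t=z_1^{N_1}$. The $y_j$ define a point
$y\in X(K)$ with $v(\varphi(y))=0$. Moving $y_j$ in its fibre by less than $\vr_j^j$ does not
change $y$. We may therefore assume that $y_j$ lies on no rational curve in its fibre.

The elements $\vr$, $\vr^\alpha$, $c_l$ are algebraically independent over $k$. So $y$ lies over
the generic point of the $k$-variety $X$. Let $X_\vr$ be the fibre over $K$ that contains $y$.
Since the general fibre is not uniruled,
\begin{equation}\label{norat}
\mbox{no rational curve in $X_\vr$ passes through $y$.}
\end{equation}

Choose derivations $d_l$ of $F$ over $k$ with $d_l(c_{l'})=\delta_{ll'}$, and put
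$\partial_l=\partial_{d_l,0}$. In case a) this defines $\partial_1,\dots,\partial_{n-1}$, and we
add
$$\partial_n=\partial_{0,\lambda},\qquad\mbox{where }\lambda(1)=0,\ \lambda(\alpha)=1 .$$
We regard the coordinate ring $k[C]$ as a subring of $k[[t]]$ by Taylor expansion. The $\partial_l$
vanish on its image under $t\mapsto\vr$.

\pf{The limit section.} Let $R$ be the ring of Laurent series $G=\sum_{\nu\in{\mathbb Z}}g_\nu t^\nu$
over $H$ with
$$v(g_\nu)\ge\max(0,-2\nu).$$
It contains $k[C]$. The $\partial_l$ act on $R$ coefficientwise, and they kill $k[C]$. For $0<a<2$
we have the Gauss valuation
$$v_a(G)=\min_\nu\big(v(g_\nu)+a\nu\big).$$
By (\ref{der}), $v_a(\partial_lG)\ge v_a(G)$, and this persists on the fraction field of $R$.

Reducing the coefficients gives a ring homomorphism $R\to F[[t]]$, $G\mapsto\tilde G$. Let
${\mathfrak p}$ be its kernel. It is stable under $\partial_{d,\lambda}$, which induces the
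coefficientwise action of $d$ on $F[[t]]$. We note that
\begin{equation}\label{slope}
\lim_{a\to0}v_a(G)/a={\rm ord}_t\,\tilde G\qquad(=\infty\ \mbox{ if }\tilde G=0).
\end{equation}
Indeed, the terms with $\nu<0$ have valuation at least $2-a$. Each of the finitely many terms with
$0\le\nu<M$ either survives in $\tilde G$ or has $v(g_\nu)>0$. The terms with $\nu\ge M$ have
valuation at least $aM$.

A uniformly bounded sequence of holomorphic functions on the annuli $\vr_j^2<|t|<1$ defines an
element of $R$ through its Laurent coefficients, by Cauchy's estimates. The same estimates bound
the tails of the series uniformly by arbitrarily high powers of $\vr_j$. Consequently this
assignment is a ring homomorphism, and it is compatible with taking Taylor coefficients at
$t=\vr_j$, respectively $t=\vr$.

Let $u_j$ be the section through $y_j$ given by Claim 1 with $\epsilon=\vr_j^2$.

\head{Claim 2} {\sl One can write $u_j=[U_{j,0}:\dots:U_{j,N}]$ with uniformly bounded holomorphic
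functions without common zeros, in such a way that their limit $U\in R^{N+1}$ has $\tilde U\ne0$.}

\pf{Proof of Claim 2} Line bundles on an annulus are trivial, so $u_j$ has some holomorphic lift
$U_j$ to $\C^{N+1}\setminus\{0\}$. The mass of the measure $\mu_j=\frac1{2\pi}\Delta\log\|U_j\|$ is
proportional to the Fubini--Study area of $u_j$. It is therefore at most a constant $A'$. Put
$p_j(t)=\int\log|t-\zeta|\,d\mu_j(\zeta)$. The function $\log\|U_j\|-p_j$ is harmonic on the
annulus. After multiplying $U_j$ by a nowhere vanishing holomorphic function, we may assume that
$$\log\|U_j\|=p_j+\beta_j\log|t|,\qquad 0\le\beta_j<1 .$$
Then $\|U_j\|\le2^{A'}$. The mean of $p_j$ on $|t|=\frac12$ is at least $-A'\log2$, so the maximum
of $\|U_j\|$ on this circle is at least $2^{-A'-1}$. If $\tilde U$ were zero, every Laurent
coefficient of $U_j$ would tend to $0$. By Cauchy's estimates, $U_j$ would then tend to $0$
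uniformly on the circle, which is impossible. \hfill$\square$

\medskip
The vector $U$ satisfies the equations of $X$. So it defines a point $u$ of $X$ over the fraction
field of $R$. After a linear change of coordinates over $\Q$, we may assume that all $U_i$ are
nonzero. Write
$$U_i(\vr+w)=b_iw^{e_i}+\mbox{higher terms},\qquad b_i\in K^\times .$$
The value $u(\vr)\in X_\vr(K)$ is the value at $w=0$ of the rational map
$[b_0w^{e_0}:\dots:b_Nw^{e_N}]$. We have to exclude that $y$ has been lost on a bubble.

\head{Claim 3} {\sl $u(\vr)=y$.}

\pf{Proof of Claim 3} The $\nu$-th Taylor coefficient of $U_{j,i}$ at $\vr_j$ is
$O((2/\vr_j)^\nu)$, uniformly in $\nu$. It is negligible for $\nu<e_i$. For $\nu=e_i$ we call it
$b_{j,i}$; this sequence represents $b_i$. Hence there is an $M_0$ such that, for every $M>M_0$,
$$U_{j,i}(\vr_j+w)=b_{j,i}\,w^{e_i}\big(1+O(\vr_j^{M-M_0})\big)\qquad\mbox{on }|w|=\vr_j^M .$$
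By Rouch\'e's theorem there are exactly $e_i$ zeros inside each of these circles. These zeros are
therefore negligible. Let $P_{j,i}(w)$ be the monic polynomial with these zeros. The quotient
$U_{j,i}/P_{j,i}$ equals $b_{j,i}(1+O(\vr_j^{M-M_0}))$ on the circle, and hence on the disc.

The polynomials $b_{j,i}P_{j,i}$ define a morphism $Q:\PP^1\to\PP^N$ over $\sC$. By what we have
just shown, for negligible $w=(w_j)$ the points $Q(w)$ and $(u_j(\vr_j+w_j))$ have the same
reduction in $\PP^N(K)$. This reduction lies in $X_\vr$, and for $w=0$ it is $y$.

By the properness of the space of stable maps [FP], the graph of $Q$, marked at $w=0$, specializes
to a stable map of genus zero to $\PP^1\times\PP^N$ over $K$. One of its components is the graph of
$[b_0w^{e_0}:\dots:b_Nw^{e_N}]$. The part lying over $0\in\PP^1$ is a point or a connected tree of
rational curves, and its image in $\PP^N$ contains both $y$ and $u(\vr)$. By Hensel's lemma, the
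smooth points of such a tree are specializations of points with negligible $w$. So the tree maps
into $X_\vr$. By (\ref{norat}) its image is the single point $y$. \hfill$\square$

\pf{The Jacobian.} Let ${\mathbb F}\supset k[C]$ be a field with derivations
$\partial_1,\dots,\partial_n$ that kill $k[C]$, and let $q$ be an ${\mathbb F}$-point of $X$ over
$C$. Applying $\partial_l$ to the coordinates of $q$ gives a tangent vector $\partial_lq$ to the
fibre. Put
$$\Phi(q)=s\big((\partial_1q\wedge\dots\wedge\partial_nq)^{\otimes m}\big)\in{\mathbb F}.$$
This has two properties.

\smallskip\noindent
i) Suppose that $q$ extends to a point of $X^*$ with values in a local ring $S\subset{\mathbb F}$
that is stable under the $\partial_l$. Then $\Phi(q)\in S$. If the maximal ideal is also stable,
then $\Phi$ commutes with passage to the residue field. Both statements hold because $s$ is a
regular section of $(\Omega^n_{X^*/C^*})^{\otimes m}$.

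\smallskip\noindent
ii) Let $v'$ be a valuation of ${\mathbb F}$ that is nonnegative on $k[C]$, with $v'(t)>0$ and
$v'(\partial_lG)\ge v'(G)$ for all $G$ and $l$. Then $v'(\Phi(q))\ge0$, and the inequality is
strict if $s$ vanishes at the centre of $v'$ on $X$. Indeed, $\Omega^1_{X/C}(\log)$ is generated at
the centre by differentials and logarithmic differentials of regular functions. On all of these,
$\partial_lq$ takes values in the valuation ring.

\smallskip
By our choice of derivations, $\vartheta(\partial_1y\wedge\dots\wedge\partial_ny)=1$. Hence
$\Phi(y)=\varphi(y)$, and
\begin{equation}\label{unit}
v(\Phi(y))=0 .
\end{equation}

\head{Claim 4} {\sl $v_a(\Phi(u))=0$ for all $0<a<2$.}

\pf{Proof of Claim 4} Fix $0<a_0<1<a_1<2$. Let ${\cal A}\supset R$ be the ring of Laurent series
over $H$ that converge on the annulus $a_0\le v(t)\le a_1$. It is a principal ideal domain
[FvdP, Ch.~2], it is stable under the $\partial_l$, and $t$ is a unit in it. Since $X$ is
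projective over $C$, the point $u$ extends to a point of $X^*$ over the localization of ${\cal A}$
at every maximal ideal. By i), $\Phi(u)\in{\cal A}$. The function $a\mapsto v_a(\Phi(u))$ on
$[a_0,a_1]$ is thus a minimum of affine functions, so it is concave. By ii) it is nonnegative.

The ideal $(t-\vr)$ is stable under the $\partial_l$, by (\ref{der}). By i) and Claim 3, the value
of $\Phi(u)$ at $t=\vr$ is $\Phi(y)$. So (\ref{unit}) gives
$$v_1(\Phi(u))\le v(\Phi(y))=0 .$$
A nonnegative concave function that vanishes at an interior point is identically zero.
\hfill$\square$

\pf{End of the proof.} By Claim 2, $u$ extends to a point over the local ring $R_{\mathfrak p}$.
It is a point of $X^*$, since $t\notin{\mathfrak p}$. Its reduction is a point
$\tilde u\in X(F((t)))$. By i), $\Phi(u)$ lies in $R_{\mathfrak p}$ and reduces to
$\Phi(\tilde u)$, formed with the induced derivations of $F((t))$. Claim 4 and (\ref{slope}) now
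give
\begin{equation}\label{final}
{\rm ord}_t\,\Phi(\tilde u)=0 .
\end{equation}

In case a), $\partial_n=\partial_{0,\lambda}$ induces the zero derivation of $F((t))$. So
$\Phi(\tilde u)=0$, which contradicts (\ref{final}). This proves a).

In case b), $\tilde u$ extends to a section of $X$ over $F[[t]]$. By (\ref{final}) and ii),
applied to $v'={\rm ord}_t$, the form $s$ does not vanish at the point where this section meets
$Y$. A section has intersection number $1$ with $Y=\sum N_iY_i$. So this point lies on a component
with $N_i=1$, which proves b). \hfill$\square$

\section{References}

\bib{AP} Alexeev, V. and Pardini, R.: Explicit compactifications of moduli spaces of Campedelli and
Burniat surfaces. {\sl arXiv:0901.4431.}

\bib{BCHM} Birkar, C., Cascini, P., Hacon, C. and McKernan, J.: Existence of minimal models for
varieties of log general type. {\sl J. Amer. Math. Soc. 23 (2010), 405--468.}

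\bib{FO} Fukaya, K. and Ono, K.: Arnold conjecture and Gromov--Witten invariant.
{\sl Topology 38 (1999), 933--1048.}

\bib{FP} Fulton, W. and Pandharipande, R.: Notes on stable maps and quantum cohomology.
{\sl Proc. Symp. Pure Math. 62, Part 2 (1997), 45--96.}

\bib{FvdP} Fresnel, J. and van der Put, M.: Rigid analytic geometry and its applications.
{\sl Birkh\"auser, 2004.}

\bib{G} Griffiths, P.: Periods of integrals on algebraic manifolds III.
{\sl Publ. Math. IHES 38 (1970), 125--180.}

\bib{HX} Hacon, C. and Xu, C.: Existence of log canonical closures.
{\sl Invent. Math. 192 (2013), 161--195.}

\bib{JZ} Jost, J. and Zuo, K.: Representations of fundamental groups of algebraic manifolds and
their restrictions to fibers of a fibration. {\sl arXiv preprint, October 2000.}

\bib{Ka} Kaplansky, I.: Maximal fields with valuations. {\sl Duke Math. J. 9 (1942), 303--321.}

\bib{KLMM} Konno, H., Lin, J., Mukherjee, A. and Mu\~noz-Ech\'aniz, J.: On four-dimensional Dehn
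twists and Milnor fibrations. {\sl arXiv:2409.11961.}

\bib{KM} Koll\'ar, J. and Mori, S.: Birational geometry of algebraic varieties.
{\sl Cambridge Univ. Press, 1998.}

\bib{Ko} Koll\'ar, J.: Families of varieties of general type. {\sl Cambridge Univ. Press, 2023.}

\bib{KY} Keel, S. and Yu, T. Y.: The Frobenius structure theorem for affine log Calabi--Yau
varieties containing a torus. {\sl Ann. of Math. 198 (2023), 419--536.}

\bib{LMP} Lalonde, F., McDuff, D. and Polterovich, L.: Topological rigidity of Hamiltonian loops
and quantum homology. {\sl Invent. Math. 135 (1999), 369--385.}

\bib{LR} Lightstone, A. H. and Robinson, A.: Nonarchimedean fields and asymptotic expansions.
{\sl North-Holland, 1975.}

\bib{LSZ} Lu, X., Sun, R. and Zuo, K.: Topological hyperbolicity of moduli spaces of elliptic
surfaces. {\sl arXiv:2103.12490.}

\bib{LT} Li, J. and Tian, G.: Virtual moduli cycles and Gromov--Witten invariants of general
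symplectic manifolds. {\sl Topics in symplectic 4-manifolds, Int. Press (1998), 47--83.}

\bib{Mc} McLean, M.: Floer cohomology, multiplicity and the log canonical threshold.
{\sl Geom. Topol. 23 (2019), 957--1056.}

\bib{MN} Musta\c t\u a, M. and Nicaise, J.: Weight functions on non-archimedean analytic spaces and
the Kontsevich--Soibelman skeleton. {\sl Algebr. Geom. 2 (2015), 365--404.}

\bib{MS} McDuff, D. and Salamon, D.: Introduction to symplectic topology, third edition.
{\sl Oxford Univ. Press, 2017.}

\bib{NX} Nicaise, J. and Xu, C.: The essential skeleton of a degeneration of algebraic varieties.
{\sl Amer. J. Math. 138 (2016), 1645--1667.}

\bib{O} Oda, T.: A note on ramification of the Galois representation on the fundamental group of an
algebraic curve II. {\sl J. Number Theory 53 (1995), 342--355.}

\bib{P} Pieloch, A.: Sections and unirulings of families over $\PP^1$.
{\sl Geom. Funct. Anal. 34 (2024).}

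\bib{S1} Seidel, P.: $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology
rings. {\sl Geom. Funct. Anal. 7 (1997), 1046--1095.}

\bib{S2} Seidel, P.: Lectures on four-dimensional Dehn twists.
{\sl Lecture Notes in Math. 1938 (2008), 231--267.}

\bib{Ta} Takayama, S.: On moderate degenerations of polarized Ricci-flat K\"ahler manifolds.
{\sl J. Math. Sci. Univ. Tokyo 22 (2015), 469--489.}

\bib{Te} Temkin, M.: Metrization of differential pluriforms on Berkovich analytic spaces.
{\sl arXiv:1410.3079.}

\bib{To} Tosatti, V.: Families of Calabi--Yau manifolds and canonical singularities.
{\sl Int. Math. Res. Not. (2015), 10586--10594.}

\bib{W} Wang, C.-L.: Quasi-Hodge metrics and canonical singularities.
{\sl Math. Res. Lett. 10 (2003), 57--70.}

\bib{Z} Zuo, K.: Hodge theory and Higgs bundle on moduli spaces of smooth varieties with semi-ample
canonical line bundles, negativity and hyperbolicity. {\sl arXiv:2201.08015.}

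\end{document}
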